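\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\uGL}{\mathbf{GL}}
\newcommand{\uPGL}{\mathbf{PGL}}
\newcommand{\uU}{\mathbf{U}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\DeclareMathOperator{\Spec}{Spec}
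\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Nrd}{Nrd}

\title[A Lefschetz Principle for Torsors]{A Lefschetz Principle for Torsors and Hermitian Forms over Semilocal Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a connected commutative ring containing a field. We show that, once enough generic variables have been adjoined to it, $R$ has a subfield $K$ such that $\HH^1(K,G)\to\HH^1(R,G)$ is bijective for every smooth affine $K$-group $G$ with reductive neutral component. No variables are needed when $R$ is a semilocal ring of a variety over an uncountable field, however singular. For semilocal rings of mixed characteristic, the same holds with an unramified semilocal principal ideal domain in place of $K$.
It follows that every first-order statement about torsors which is true over fields is true over connected semilocal rings that contain a field and have infinite residue fields, and that the torsors of an arbitrary connected semilocal ring embed naturally in those of a field.
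We apply this to prove Serre's Conjecture~II and its real analogue for classical groups, $\mathrm{G}_2$ and $\mathrm{F}_4$ over the former class of rings, and to extend to them the Pfister factor theorem and the structure theorems for Albert algebras and for algebras of degree~$8$. We also obtain a short proof of First's exact octagon of Witt groups.
\end{abstract}

\maketitle

\section*{Introduction}

Many theorems about quadratic forms, algebras with involution and torsors over fields have been extended to semilocal rings. Examples include Springer's odd degree theorem \cite{GN}, norm principles \cite{OPZ}, reduction of structure to finite subgroups \cite{CGR}, and First's exact octagon of Witt groups \cite{Fir}. Each extension has required its own proof, and this proof can be far longer than the original one: the exactness of the octagon takes a few pages over a field, and most of \cite{Fir} over a semilocal ring.

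For regular rings, the Grothendieck--Serre and purity conjectures predict that one can pass to the fraction field; see \cite{CF,Liu,Tur} for recent progress. For singular rings, the fraction field does not even detect Brauer classes.

In this paper, we show that a general passage from fields to semilocal rings exists nonetheless, with no regularity assumption. The field to use is a suitably generic \emph{subfield}.

\subsection*{The Main Result}

Call a smooth affine group scheme \emph{admissible} if it is an extension of a finite \'etale group by a reductive group. Call a ring $R$ \emph{rich} if it is uncountable and any family of fewer than $|R|$ primitive polynomials in $R[x_1,\dots,x_n]$ takes unit values at a common point. Semilocal rings of varieties over an uncountable field are rich. Every ring $R$ has a rich faithfully flat extension, namely the Nagata ring $R(T)$ on a large set of variables $T$.

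Let $R$ be connected and rich. Our main result (Theorems~\ref{TH:main} and~\ref{TH:torsors}) states that if $R$ contains a field, then it has a subfield $K$ for which
\[
\HH^1(K,G)\longrightarrow \HH^1(R,G)
\]
is bijective for \emph{every} admissible $K$-group $G$. Moreover, a homogeneous space of a reductive $K$-group with smooth stabilizers has a $K$-point as soon as it has an $R$-point. If $R$ is semilocal and contains no field, the same is true for a homomorphism $\Lambda\to R$ in which $\Lambda$ is an unramified semilocal principal ideal domain.

For example, every local ring of a real or complex variety has a subfield with the same quadratic forms, the same Azumaya algebras with involution, the same semisimple groups and the same finite \'etale algebras. In particular, its Witt ring is the Witt ring of a field.

\medskip

Two transfer principles follow. Regard the sets $\HH^1(R,G)$, together with the maps induced by homomorphisms of admissible groups, as a first-order structure $\calH(R)$.
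\begin{enumerate}[label=(\arabic*)]
\item If $R$ is connected semilocal, contains a field and has infinite residue fields, then $\calH(R)$ embeds \emph{elementarily} in $\calH(K)$ for some field $K$ (Theorem~\ref{TH:Lefschetz}). Thus, every first-order theorem about torsors over fields holds over $R$. Any one such theorem also holds in mixed characteristic, once the residue characteristics are large enough (Corollary~\ref{CR:large}).
\item If $R$ is \emph{any} connected semilocal ring, then $\calH(R)$ embeds in $\calH(F)$ for some field $F$ (Theorem~\ref{TH:embedding}).
\end{enumerate}

The proof rests on a simple observation. A unit $u\in R$ need not lie in a subfield of $R$. However, if $t$ is generic, then $ut^2$ does, and it defines the same quadratic form. In the same way, any $R$-point of a homogeneous space $Z$ can be translated to a point which maps all of $\Spec R$ to the generic point of $Z$. We iterate this transfinitely.

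The ingredients have a history. Moving points in $\uGL_N/G$ underlies the theory of versal torsors \cite{GMS}, passing to $R(T)$ is a standard device in general position arguments (see \cite{Tur}, for instance), and our tower of function fields is modelled on Merkurjev's \cite{Mer}. The new point is that the whole tower can be built inside the given ring.

\subsection*{Applications}

The best known use of the exact sequence underlying the octagon is the proof, by Bayer-Fluckiger and Parimala \cite{BP1}, of Serre's Conjecture~II for classical groups over fields. We show that Conjecture~II over fields implies Conjecture~II over the rings in (1), one Dynkin type at a time (Theorem~\ref{TH:Serre}). Consequently, if such a ring $R$ has \'etale cohomological dimension at most $2$, then $\HH^1(R,G)$ is trivial for every simply connected $G$ of classical type or of type $\mathrm{G}_2$ or $\mathrm{F}_4$, provided the relevant torsion primes are invertible. The real Hasse principle of \cite{BP2} extends as well (Theorem~\ref{TH:Hasse}).

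Over the same rings, we obtain Becher's Pfister factor theorem, Rowen's theorem on algebras of degree $8$, and the fact that every Albert algebra is a Tits construction (Theorem~\ref{TH:structure}). Over every connected semilocal ring in which $2$ is invertible, we show that Witt groups of Azumaya algebras with involution embed in Witt groups over a field, and that isotropic totally decomposable orthogonal involutions are hyperbolic (Theorem~\ref{TH:Witt}). Finally, in~\ref{subsec:exact} we transfer exact sequences of Witt groups, and recover the main theorem of \cite{Fir} in full from its field case.

\medskip

The method has limits. The field $F$ in (2) is not the fraction field, so (2) does not address the Grothendieck--Serre conjecture. In small mixed characteristic, statements asserting the \emph{existence} of a torsor are reduced only to principal ideal domains. When some residue field is small, such statements are in general obtained over $R(T)$ rather than over $R$.

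\subsection*{Outline}

Section~\ref{sec:rich} concerns rich rings and descent from $R(T)$ to $R$. The main result is proved in Section~\ref{sec:coefficient}, and the transfer principles in Section~\ref{sec:transfer}. Section~\ref{sec:applications} contains the applications.

\section*{Notation and Conventions}

Rings are commutative and nonzero, and are not assumed to be noetherian. A ring is connected if its spectrum is. Cohomology is \'etale cohomology. Reductive group schemes have connected fibers, and $G^0$ is the neutral component of an admissible group $G$. An open subscheme of an $R$-scheme is \emph{$R$-dense} if it is dense in every fiber.

A polynomial over $R$ is \emph{primitive} if its coefficients generate the unit ideal. Given a set of variables $T$, the Nagata ring $R(T)$ is the localization of $R[T]$ at all primitive polynomials. If $R$ is semilocal, then so is $R(T)$. If $R'$ is a connected $R$-algebra, then $R'\otimes_RR(T)$ is connected, because its spectrum is a limit of $R'$-dense open subschemes of affine spaces over $R'$.

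Whenever involutions or hermitian forms appear, $2$ is assumed to be invertible, $\veps\in\{\pm1\}$, and the terminology is that of \cite[\S\S1--2]{Fir}.

\section{Rings With Generic Points}
\label{sec:rich}

We introduce the rings to which the main result applies, and explain how to return from them to a given ring.

\subsection{Rich Rings}

Every $R$-dense open $V\subseteq\bbA^n_R$ $(n\geq1)$ contains the nonvanishing locus of a primitive polynomial. Indeed, the ideal of the complement of $V$ contains $f_1,\dots,f_m$ whose coefficients together generate $R$, and we may take $\sum_i x_1^{iN}f_i$ with $N$ large.

Recall that $R$ satisfies the \emph{primitive criterion} if
\begin{enumerate}[label=(PC)]
\item every primitive polynomial over $R$ takes a unit value.
\end{enumerate}
Equivalently, every $R$-dense open subscheme of $\bbA^n_R$ has an $R$-point. Semilocal rings with infinite residue fields satisfy (PC), and so do all local-global rings with infinite residue fields \cite{EG}. Likewise, an uncountable ring $R$ is rich precisely when any family of fewer than $|R|$ $R$-dense open subschemes of $\bbA^n_R$ has a common $R$-point. Rich rings satisfy (PC).

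\begin{lem}\label{LM:PC}
Suppose that $R$ satisfies {\rm (PC)}.
\begin{enumerate}[label=(\roman*)]
\item Finite projective $R$-modules of constant rank are free.
\item Finite free $R$-algebras satisfy {\rm (PC)}.
\item A finitely presented $R$-scheme with an $R(T)$-point has an $R$-point.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $P$ has rank $n$ and is a quotient of $R^m$, then the $n$-tuples mapping to a basis of $P$ form an $R$-dense open subscheme of $\bbA^{mn}_R$.

(ii) The norm of a primitive polynomial is primitive, as one checks on geometric fibers.

(iii) The point is defined over $R[t_1,\dots,t_n,f^{-1}]$ for some primitive $f$.
\end{proof}

\begin{lem}\label{LM:rich}
Let $R$ be a ring.
\begin{enumerate}[label=(\roman*)]
\item If $T$ is uncountable and $|T|\geq|R|$, then $R(T)$ is rich.
\item If $R$ is semilocal and uncountable, and $|R/\frakm|=|R|$ for every maximal ideal $\frakm$, then $R$ is rich.
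\item If $R$ satisfies {\rm (PC)}, then $R$ has a rich elementary extension.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $|R(T)|=|T|$. After clearing denominators, a primitive polynomial over $R(T)$ becomes an element of $R[T][x_1,\dots,x_n]$ which is primitive over $R$. Fewer than $|T|$ such polynomials involve fewer than $|T|$ members of $T$. Substitute $n$ unused members for $x_1,\dots,x_n$.

(ii) In each $R/\frakm$, choose $n$ elements which are algebraically independent over the subfield generated by all the coefficients, and use the Chinese Remainder Theorem.

(iii) Let $\kappa\geq|R|$ be an uncountable regular cardinal. Products of primitive polynomials are primitive. Hence, by the compactness and L\"owenheim--Skolem theorems, a ring $R_\alpha$ of cardinality at most $\kappa$ which satisfies (PC) has an elementary extension $R_{\alpha+1}$ of cardinality $\kappa$ containing, for each $n$, an $n$-tuple at which all primitive polynomials of $R_\alpha[x_1,\dots,x_n]$ take unit values. Condition (PC) is first-order, so we can start from $R_0=R$ and continue, taking unions at limit ordinals. The ring $R_\kappa$ is rich, because each of its subsets of cardinality less than $\kappa$ lies in some $R_\alpha$ with $\alpha<\kappa$.
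\end{proof}

From now on, $T$ denotes a set as in (i). Note that being connected and containing a field both pass to elementary extensions.

\subsection{Descent From Nagata Rings}

The next two lemmas replace Lemma~\ref{LM:PC}(iii) when $R$ has finite residue fields. The proof of the first uses the re-embedding technique of Panin and \v{C}esnavi\v{c}ius, see \cite[\S6]{Ces}, and the following theorem of Panin--Stavrova and \v{C}esnavi\v{c}ius--Fedorov \cite[Theorem~3.5]{CF}: \emph{if $H$ is a reductive group over a semilocal ring $R$, then the restrictions of an $H$-torsor on $\bbP^1_R$ to any two sections are isomorphic.}

\begin{lem}\label{LM:Nagata-torsors}
Let $G$ be an admissible group over a connected semilocal ring $R$. Then $\HH^1(R,G)\to\HH^1(R(T),G)$ is injective.
\end{lem}

\begin{proof}
Let $Y$ be the scheme of isomorphisms between two $G$-torsors, and suppose it has an $R(T)$-point. Then $Y$ is a torsor under an admissible group; let $H$ be its neutral component. The scheme $Y/H$ is finite \'etale and its connected components stay connected over $R(T)$, so the induced $R(T)$-point of $Y/H$ comes from an $R$-point. The fiber $E$ over this point is an $H$-torsor which is trivial over $R(t_1)\cdots(t_n)$ for some $n$. We must show that $E$ is trivial. By induction and a limit argument, we may assume that $n=1$ and $R$ is noetherian.

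Then $E$ is trivial over $\bbP^1_R\setminus D$, where $D=\Spec B$ is closed in $\bbP^1_R$, finite over $R$, and contains the zero section. Let $J\subseteq B$ be the ideal of this section, and let $r$ be the number of closed points of $D$. Fix $N\geq2$ such that the affine line over each finite field $R/\frakm$ has at least $r$ closed points of every degree $\geq N$. By the Chinese Remainder Theorem, there is a monic $g\in B[y]$ of degree $N+1$ with invertible discriminant such that $g\equiv yg_1\bmod J$, and such that the following holds at each closed point of $D$ with finite residue field: $g_1$ is irreducible if the point lies on the zero section, and $g$ is irreducible otherwise.

Lifting $g$ to an affine neighborhood of $D$, we get an affine curve $C$, \'etale over $\bbP^1_R$, in which the preimage $D'$ of $D$ is finite over $R$ and contains a section $s$. Let $D''\subseteq C$ be defined by the square of the ideal of $D'$. For each $k=R/\frakm$, the scheme $D''_k$ embeds in $\bbA^1_k$. If $k$ is infinite, this holds because its algebra is generated by one element over an algebraic closure, and being a generator is an open condition. If $k$ is finite, it holds because the local rings of $D''_k$ have the form $k'[x]/(x^m)$, with one rational point and at most $r$ further points, all of degree $\geq N$.

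Lift these embeddings to a morphism $b\colon C\to\bbA^1_R$. Then $b$ is \'etale along $D'$, and $b|_{D'}$ is a closed immersion by Nakayama's Lemma. After shrinking $C$ around $D'$, the map $b$ is \'etale and $b^{-1}(b(D'))=D'$. Since $E$ is trivial over $C\setminus D'$, we can glue $E_C$ to the trivial torsor on $\bbP^1_R\setminus b(D')$. The resulting torsor on $\bbP^1_R$ restricts to $E$ along $b\circ s$ and is trivial at infinity. Hence $E$ is trivial.
\end{proof}

By a \emph{complex of Witt groups} over $R$ we mean a chain complex
\[
\calW(S):\qquad\cdots\to W_{\veps_j}(A_j\otimes_RS,\sigma_j)\to W_{\veps_{j+1}}(A_{j+1}\otimes_RS,\sigma_{j+1})\to\cdots
\]
which is natural in the commutative $R$-algebra $S$, where the $(A_j,\sigma_j)$ are separable projective $R$-algebras with involution.

\begin{lem}\label{LM:Nagata-Witt}
Let $\calW$ be a complex of Witt groups over a semilocal ring $R$ whose maps commute with Scharlau transfers. Then $\calW(R)\to\calW(R(T))$ is injective on homology. In particular, $W_\veps(A,\sigma)\to W_\veps(A\otimes_R R(T),\sigma)$ is injective.
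\end{lem}

\begin{proof}
A class in the kernel vanishes over $R[t_1,\dots,t_n,f^{-1}]$ for some primitive $f$. Substituting suitable powers of one variable $x$ for the $t_i$, we may assume $f\in R[x]$. Choose a monic $p\in R[x]$ of odd degree $d$ which is coprime to $f$ modulo every maximal ideal, as in \cite[Lemma~3.1]{Tur}. Then the class vanishes over $R'=R[x]/(p)$. Let $s\colon R'\to R$ take the coefficient of $x^{d-1}$. The form $(u,v)\mapsto s(uv)$ is unimodular and Witt equivalent to $\langle1\rangle$. Hence the transfer along $s$ is a left inverse of $\calW(R)\to\calW(R')$.
\end{proof}

\section{Coefficient Rings}
\label{sec:coefficient}

In this section we prove the main result.

\subsection{Locally Homogeneous Schemes}

A \emph{locally homogeneous scheme} over a ring $\Lambda$ is a pair $(H,Z)$, where $H$ is a reductive $\Lambda$-group acting on a smooth quasi-projective $\Lambda$-scheme $Z$ in such a way that
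\[
H\times Z\to Z\times Z,\qquad (h,z)\mapsto(hz,z)
\]
is smooth. All orbit maps are then smooth, hence open.

\begin{example}\label{EX:homogeneous}
Let $\Lambda$ be a field or a principal ideal domain, and let $G$ be an admissible $\Lambda$-group.

(i) A $G$-torsor is locally homogeneous under $G^0$. A finite \'etale scheme is locally homogeneous under the trivial group.

(ii) There is a closed embedding $G\subseteq\uGL_N$. The quotient $\uGL_N/G$ is a smooth affine scheme \cite[\S9.4, \S9.7]{Alp}, and it is locally homogeneous under $\uGL_N$.

(iii) The scheme of parabolic subgroups of a reductive group $H$ is locally homogeneous under $H$.
\end{example}

\begin{lem}\label{LM:unirational}
Let $\Lambda$ be an infinite field, or a semilocal principal ideal domain with infinite residue fields, and let $H$ be a reductive $\Lambda$-group. Then there are a $\Lambda$-dense open $V\subseteq\bbA^n_\Lambda$ and a morphism $\vphi\colon V\to H$ which is dominant on every fiber.
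\end{lem}

\begin{proof}
Let $k$ be the residue field of a maximal ideal. The group $H_k$ is generated by its maximal $k$-tori \cite[Proposition~A.2.11]{CGP}, so the multiplication map from a suitable finite product of them to $H_k$ is dominant. These tori lift to maximal tori of $H$: pass to the adjoint group and lift a regular semisimple element of the Lie algebra, see \cite[Example~2.13]{GS}. Doing this for all maximal ideals, we get tori $S_1,\dots,S_m\subseteq H$ such that $\prod_iS_i\to H$ is dominant on every closed fiber. By generic flatness and the fiberwise criterion, this map is flat at some point, so it is also dominant on the generic fiber.

As $\Lambda$ is normal, $\prod_iS_i$ splits over a finite \'etale extension $\Lambda'$. By means of the norm, it is therefore a quotient of a power of the Weil restriction of $\Gm$ from $\Lambda'$ to $\Lambda$. The latter is $\Lambda$-dense in an affine space.
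\end{proof}

\subsection{The Construction}

A homomorphism $\Lambda\to R$ is called a \emph{coefficient ring} of $R$ if the following hold:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\Lambda$ is a field, or a semilocal principal ideal domain of characteristic $0$ in which every maximal ideal is locally generated by a prime number. Every maximal ideal of $\Lambda$ has infinite residue field and lies in the image of $\Spec R$.
\item\label{C2} $Z(R)=H(R)\cdot Z(\Lambda)$ for every locally homogeneous scheme $(H,Z)$ over $\Lambda$.
\end{enumerate}
If $\Lambda$ is a field, we regard it as a subring of $R$ and call it a \emph{coefficient field}. It is not required to map onto a residue field.

\begin{thm}\label{TH:main}
Let $R$ be a connected rich ring. If $R$ contains a field, then it has a coefficient field. If $R$ is semilocal, then it has a coefficient ring.
\end{thm}

We first treat a single instance of \ref{C2}.

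\begin{lem}\label{LM:step}
Let $R$ be connected and rich, and let $\Lambda\to R$ satisfy \ref{C1} and $|\Lambda|<|R|$. Let $(H,Z)$ be locally homogeneous over $\Lambda$, and let $z\in Z(R)$. Then there is a factorization $\Lambda\subseteq\Lambda'\to R$ such that $\Lambda'\to R$ satisfies \ref{C1}, $|\Lambda'|=|\Lambda|$ and $z\in H(R)\cdot Z(\Lambda')$. If $\Lambda$ is a field, then so is $\Lambda'$.
\end{lem}

\begin{proof}
Choose $\vphi\colon V\to H$ as in Lemma~\ref{LM:unirational}, and define $\psi\colon V_R\to Z$ by $\psi(v)=\vphi(v)z$. Let $U\subseteq Z$ be a $\Lambda$-dense open subscheme. Over any residue field of $R$, the map $\vphi$ is dominant and the orbit of $z$ is open. Hence $\psi^{-1}(U)$ is $R$-dense in $\bbA^n_R$. There are at most $|\Lambda|$ such $U$. As $R$ is rich, some $v\in V(R)$ lies in all the subschemes $\psi^{-1}(U)$. Put $z'=\vphi(v)z$.

Let $\Sigma$ be the finite set of generic points of the fibers of $Z\to\Spec\Lambda$. Since $Z$ is smooth, the local ring of $Z$ at a point of $\Sigma$ is either a field, or a discrete valuation ring with the same uniformizer as the corresponding localization of $\Lambda$. In particular, $\Sigma$ is stable under generization. Thus, if $\zeta\in Z\setminus\Sigma$, then the complement of the closure of $\zeta$ is $\Lambda$-dense. It follows that the image $\Sigma'$ of $z'\colon\Spec R\to Z$ is contained in $\Sigma$.

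As $R$ is connected, $\Sigma'$ lies in one connected component of $Z$. This component is integral and quasi-projective, so $\Sigma'$ lies in an integral affine open subscheme $\Spec C$. Let $\Lambda'$ be the semilocalization of $C$ at $\Sigma'$. An element of $C$ which vanishes nowhere on $\Sigma'$ maps to a unit of $R$, so $z'$ factors through $\Spec\Lambda'$. Therefore $z\in H(R)\cdot Z(\Lambda')$. The remaining assertions follow from the description of the local rings at the points of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:main}]
If $R$ contains a field, let $O$ be its prime field. Otherwise, let $O$ be the semilocalization of $\Z$ at the finitely many primes which are not invertible in $R$. Choose an element of $R$ at which all primitive polynomials of $O[x]$ take unit values. It defines a homomorphism from $\Lambda_0:=O(x)$ to $R$, and this homomorphism satisfies \ref{C1}.

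We claim that \ref{C1} passes to the union $\Lambda$ of a chain $(\Lambda_\alpha)$ of rings mapping compatibly to $R$. This is clear for fields, so suppose that $R$ is semilocal and contains no field. Let $\frakp_1,\dots,\frakp_m\subseteq\Lambda$ be the preimages of the maximal ideals of $R$. By \ref{C1}, an element of $\Lambda_\alpha$ which is invertible in $R$ is invertible in $\Lambda_\alpha$. Hence, by prime avoidance, every maximal ideal of $\Lambda$ is one of the $\frakp_i$. If $\frakp_i\neq0$, then it contains a prime number $p$, and $\Lambda_{\frakp_i}$ is the union of a chain of discrete valuation rings, all with uniformizer $p$. It is therefore a discrete valuation ring with uniformizer $p$ and infinite residue field. A semilocal domain whose localizations are discrete valuation rings is a principal ideal domain, so the claim follows.

Let $\kappa=|R|$, and fix a surjection $\alpha\mapsto(\beta(\alpha),\gamma(\alpha))$ from $\kappa$ to $\kappa\times\kappa$ with $\beta(\alpha)\leq\alpha$. We construct a chain $(\Lambda_\alpha)_{\alpha<\kappa}$ satisfying \ref{C1} and $|\Lambda_\alpha|\leq|\alpha|+\aleph_0<\kappa$. At limit ordinals, take the union. Once $\Lambda_\alpha$ is defined, there are, up to isomorphism, at most $\kappa$ triples $(H,Z,z)$ with $(H,Z)$ locally homogeneous over $\Lambda_\alpha$ and $z\in Z(R)$. List them as $(\tau_{\alpha,\gamma})_{\gamma<\kappa}$. Then obtain $\Lambda_{\alpha+1}$ by applying Lemma~\ref{LM:step} to the base change of $\tau_{\beta(\alpha),\gamma(\alpha)}$ to $\Lambda_\alpha$.

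The ring $\Lambda=\bigcup_{\alpha<\kappa}\Lambda_\alpha$ satisfies \ref{C1}, and it is a field if $R$ contains a field. By the usual limit arguments, every locally homogeneous scheme $(H,Z)$ over $\Lambda$ comes from one over some $\Lambda_\beta$. For each $z\in Z(R)$, the triple $(H,Z,z)$ was therefore treated at some step. This proves \ref{C2}.
\end{proof}

\begin{remark}
Some largeness assumption is needed. Every subfield of $R=\overline{\Q}[x]_{(x)}$ is contained in $\overline{\Q}$, whereas $1+x$ is not a square in $R$.
\end{remark}

\subsection{Torsors and Hermitian Forms}

Throughout this subsection, $R$ is connected and rich, and $\Lambda\to R$ is a coefficient ring.

\begin{thm}\label{TH:torsors}
The following hold:
\begin{enumerate}[label=(\roman*)]
\item A locally homogeneous $\Lambda$-scheme with an $R$-point has a $\Lambda$-point.
\item $\HH^1(\Lambda,G)\to\HH^1(R,G)$ is bijective for every admissible $\Lambda$-group $G$.
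\item Base change is an equivalence from finite \'etale $\Lambda$-algebras to finite \'etale $R$-algebras.
\end{enumerate}
\end{thm}

\begin{proof}
(i) This is immediate from \ref{C2}.

(ii) Choose $G\subseteq\uGL_N$ and put $Z=\uGL_N/G$. By Lemma~\ref{LM:PC}(i), every $G$-torsor over $R$ is the fiber of $\uGL_N\to Z$ over some $z\in Z(R)$. Translating $z$ by $\uGL_N(R)$ does not change the isomorphism class of this fiber, so \ref{C2} gives surjectivity. For injectivity, apply (i) to the scheme of isomorphisms between two $G$-torsors over $\Lambda$. It is a torsor under an inner twist of $G$, which is admissible.

(iii) Essential surjectivity is (ii) for the symmetric groups. The homomorphisms between two finite \'etale $\Lambda$-algebras form a finite \'etale scheme $Z$. The map $Z(\Lambda)\to Z(R)$ is surjective by \ref{C2} with $H=1$, and injective because $\Lambda$ is connected.
\end{proof}

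By (ii), every \'etale form over $R$ of an object with admissible automorphism group descends to $\Lambda$, uniquely up to isomorphism. This applies to semisimple groups, Azumaya algebras and Albert algebras. It also applies to Azumaya algebras with involution, whose split forms have automorphism groups $\mathbf{PGO}_n$, $\mathbf{PGSp}_n$ and $\uPGL_n\rtimes\Z/2$; see \cite[III.\S8]{Knu}.

\begin{cor}\label{CR:hermitian}
Let $(A,\sigma)$ be a separable projective $\Lambda$-algebra with involution. Base change to $R$ is a bijection on isometry classes of unimodular $\veps$-hermitian spaces over $(A,\sigma)$. A space is isotropic, resp.\ hyperbolic, if and only if its base change is. In particular, $W_\veps(A,\sigma)\cong W_\veps(A_R,\sigma_R)$.
\end{cor}

\begin{proof}
Idempotents lift along nilpotent ideals, uniquely up to conjugation by units congruent to $1$. Hence the scheme of idempotents of $\mathrm{M}_n(A)$ is locally homogeneous under $\uGL_n(A)$. By \ref{C2}, every finite projective $A_R$-module is therefore isomorphic to $P_R$ for some finite projective $A$-module $P$. Since $2$ is invertible, the scheme of unimodular $\veps$-hermitian forms on $P$ is locally homogeneous under the automorphism group of $P$. Applying \ref{C2} again gives surjectivity.

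If $f_R\cong f'_R$, then $f$ and $f'$ have the same reduced rank. The isometries between them thus form a torsor under the admissible group $\uU(f)$, and $f\cong f'$ by Theorem~\ref{TH:torsors}(i). Finally, suppose that $f_R$ is the orthogonal sum of a space $g$ and the hyperbolic space on a module $L$. Both $g$ and $L$ descend to $\Lambda$, so by injectivity, the decomposition descends.
\end{proof}

\section{Transfer Principles}
\label{sec:transfer}

We now remove the assumption that $R$ is rich. In this section, $O$ denotes $\Z[1/n]$ or a prime field.

\subsection{The Language of Torsors}

Let $\calL_O$ be the first-order language with one sort for each admissible $O$-group and one function symbol for each homomorphism between such groups. An $O$-algebra $R$ defines an $\calL_O$-structure $\calH(R)$, in which the sort $G$ is interpreted as $\HH^1(R,G)$.

This language expresses triviality of torsors and reduction of structure group. It therefore expresses isotropy and hyperbolicity of forms, and cyclicity and decomposability of algebras. One can quantify over finite \'etale algebras of degree $d$ using $S_d$, over $G$-torsors on such algebras using $G\wr S_d$, and over torsors under the twisted forms of a semisimple group $G$ using $G\rtimes\Aut(G)$.

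\begin{lem}\label{LM:translation}
Every $\calL_O$-formula can be translated into a formula in the language of rings, uniformly for all $O$-algebras $R$ over which finite projective modules of constant rank are free.
\end{lem}

\begin{proof}
For each $G$, fix $Z_G=\uGL_N/G$ as in Example~\ref{EX:homogeneous}(ii). It is an affine $O$-scheme of finite type, and the map $Z_G(R)\to\HH^1(R,G)$, written $x\mapsto[x]$, is surjective. Given $u\colon G\to G'$, the isomorphisms between the two resulting $G'$-torsors on $Z_G\times Z_{G'}$ form an affine scheme $Y_u$ of finite type. The relation $u_*[x]=[y]$ says that the fiber of $Y_u$ over $(x,y)$ has an $R$-point. Taking $u=\mathrm{id}$ handles equality.
\end{proof}

\subsection{First-Order Statements}

\begin{thm}\label{TH:Lefschetz}
Let $R$ be a connected $O$-algebra which contains a field and satisfies {\rm (PC)}. Then there are an infinite field $K$ of the same characteristic and an elementary embedding $\calH(R)\to\calH(K)$. In particular, an $\calL_O$-sentence which holds over all infinite fields of this characteristic holds over $R$.
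\end{thm}

\begin{proof}
Let $R^*$ be a rich elementary extension of $R$ (Lemma~\ref{LM:rich}), and let $K$ be a coefficient field of $R^*$ (Theorem~\ref{TH:main}). The map $\calH(R)\to\calH(R^*)$ is elementary by Lemmas~\ref{LM:PC}(i) and~\ref{LM:translation}, and $\calH(K)\to\calH(R^*)$ is an isomorphism by Theorem~\ref{TH:torsors}(ii).
\end{proof}

\begin{cor}\label{CR:large}
Let $\theta$ be an $\calL_O$-sentence.
\begin{enumerate}[label=(\roman*)]
\item If $O=\Z[1/n]$ and $\theta$ holds over all fields of characteristic $0$, then there is $N$ such that $\theta$ holds over every connected semilocal ring in which $N!$ is invertible.
\item If $O=\F_p$ and $\theta$ holds over all infinite fields of characteristic $p$, then there is $N$ such that $\theta$ holds over every connected semilocal $\F_p$-algebra whose residue fields have more than $N$ elements.
\end{enumerate}
\end{cor}

\begin{proof}
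Otherwise, choose a counterexample $R_N$ for each large $N$, and let $R$ be a nonprincipal ultraproduct of these rings. Then $R$ is connected, and contains $\Q$ or $\F_p$, respectively. A primitive polynomial of degree at most $N$ over $R_N$ takes a unit value, so $R$ satisfies (PC). By Lemma~\ref{LM:translation} and \L o\'s's theorem, $\theta$ fails over $R$. This contradicts Theorem~\ref{TH:Lefschetz}.
\end{proof}

\subsection{Universal Statements}

For universal sentences, no condition on the characteristic or on the residue fields is needed. We use the theorem of Nisnevich and Guo \cite{Guo} that a generically trivial torsor under a reductive group over a semilocal Dedekind domain is trivial.

\begin{thm}\label{TH:embedding}
Let $R$ be a connected semilocal $O$-algebra. Then there are a field $F$ over $O$ and injective maps
\[
\HH^1(R,G)\hookrightarrow\HH^1(F,G),
\]
natural in the admissible $O$-group $G$. In particular, a universal $\calL_O$-sentence which holds over all fields over $O$ holds over $R$.
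\end{thm}

\begin{proof}
Let $\Lambda$ be a coefficient ring of $R(T)$, chosen to be a field if $R$ contains a field. It is an $O$-algebra by \ref{C1}. Let $F$ be its fraction field, and consider the maps
\[
\HH^1(R,G)\to\HH^1(R(T),G)\xleftarrow{\ \sim\ }\HH^1(\Lambda,G)\to\HH^1(F,G).
\]
The first is injective by Lemma~\ref{LM:Nagata-torsors}, and the second is bijective by Theorem~\ref{TH:torsors}(ii). For the third, let $Y$ be the scheme of isomorphisms between two $G$-torsors over $\Lambda$, and define $H$ as in the proof of Lemma~\ref{LM:Nagata-torsors}. Given $y\in Y(F)$, its image in the finite \'etale scheme $Y/H$ extends to a $\Lambda$-point. The fiber over this point is a generically trivial $H$-torsor, hence trivial. Thus $Y(\Lambda)\neq\emptyset$.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Serre's Conjecture II}

Let $\ell$ be a prime which is invertible in $R$, and consider the following conditions:
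\begin{enumerate}[leftmargin=4em]
\item[$(\mathrm{CD}_\ell)$] $\HH^3(R',\Z/\ell)=0$ for every finite \'etale $R$-algebra $R'$.
\item[$(\mathrm{N}_\ell)$] For every finite \'etale $R$-algebra $R'$, every root $\zeta\in R'$ of the $\ell$-th cyclotomic polynomial and all $a,b,c\in R'^\times$, the unit $c$ is a reduced norm from the symbol algebra $(a,b)_\zeta$.
\end{enumerate}
The first holds whenever $\Spec R$ has \'etale $\ell$-cohomological dimension at most $2$. For a field $K$, it is equivalent to $\cd_\ell K\leq2$.

We use two theorems about a field $K$ containing a primitive $\ell$-th root of unity. First, $c$ is a reduced norm from $(a,b)_\zeta$ if and only if the symbol $(a,b,c)$ vanishes in $\HH^3(K,\Z/\ell)$ \cite[Theorem~12.2]{MS}. Second, these symbols generate $\HH^3(K,\Z/\ell)$ \cite{Voe}. In particular, $(\mathrm{N}_\ell)$ implies $\cd_\ell\leq2$ for fields.

\begin{lem}\label{LM:H3}
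Let $K$ be a coefficient field of a connected rich ring $R$. Then $\HH^3(K,\Z/\ell)\to\HH^3(R,\Z/\ell)$ is injective.
\end{lem}

\begin{proof}
Put $\tilde R=R\otimes_KK^{\mathrm{sep}}$. It is connected by Theorem~\ref{TH:torsors}(iii). Applying Theorem~\ref{TH:torsors}(ii) to Weil restrictions along finite separable extensions of $K$, we see that $\HH^1(\tilde R,G)$ is trivial for $G=\Z/\ell$, $\Gm$ and $\uPGL_n$. Every torsion class in $\HH^2(\tilde R,\Gm)$ comes from an Azumaya algebra \cite{Gab}, so the Kummer sequence gives $\HH^2(\tilde R,\Z/\ell)=0$. The lemma now follows from the Hochschild--Serre spectral sequence of $\tilde R/R$.
\end{proof}

\begin{lem}\label{LM:CD-N}
Let $R$ be a connected ring which contains a field and satisfies {\rm (PC)}. Then $(\mathrm{CD}_\ell)$ implies $(\mathrm{N}_\ell)$.
\end{lem}

\begin{proof}
By Lemma~\ref{LM:PC}, we may replace $R$ with a connected factor of $R'$, and so assume that $R'=R$. Let $K$ be a coefficient field of $R(T)$. By Theorem~\ref{TH:torsors}, $\zeta\in K$, and $a,b,c$ agree with some $a_0,b_0,c_0\in K^\times$ up to $\ell$-th powers in $R(T)^\times$. The symbol $(a_0,b_0,c_0)$ vanishes over $R(T)$ by $(\mathrm{CD}_\ell)$, hence over $K$ by Lemma~\ref{LM:H3}. Thus $c_0$ is a reduced norm from $(a_0,b_0)_\zeta$. It follows that $c$ is a reduced norm from $(a,b)_\zeta$ over $R(T)$, and therefore over $R$ by Lemma~\ref{LM:PC}(iii).
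\end{proof}

\begin{prp}\label{PR:cd}
Let $R$ be as in Lemma~\ref{LM:CD-N}, and let $K$ be a coefficient field of a rich elementary extension $R^*$ of $R$. If $R$ satisfies $(\mathrm{CD}_\ell)$, then $\cd_\ell K\leq2$. If $2\in R^\times$ and $R[x]/(x^2+1)$ satisfies $(\mathrm{CD}_\ell)$, then $\cd_\ell K(\sqrt{-1})\leq2$.
\end{prp}

\begin{proof}
By Lemma~\ref{LM:CD-N}, $R$ satisfies $(\mathrm{N}_\ell)$. Finite \'etale algebras over $R$ and $R^*$ are free, so $(\mathrm{N}_\ell)$ is expressed by one first-order sentence for each rank. It therefore holds for $R^*$. Let $K'/K$ be a finite separable extension containing $\zeta$, and let $a,b,c\in K'^\times$. The Weil restriction to $K$ of the subscheme $\Nrd=c$ of $(a,b)_\zeta$ is a torsor under a reductive $K$-group. It has an $R^*$-point, hence a $K$-point. Thus $K$ satisfies $(\mathrm{N}_\ell)$. For the second assertion, consider only those algebras $R'$ and $K'$ which contain a square root of $-1$.
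\end{proof}

In the next theorem, the groups of type $\mathrm{D}_4$ whose associated cubic \'etale scheme has a section may be counted as a type of their own; we call them non-trialitarian.

\begin{thm}\label{TH:Serre}
Let $R$ be a connected ring which contains a field and satisfies {\rm (PC)}, e.g., a connected semilocal algebra over an infinite field. Let $G$ be a simply connected semisimple $R$-group of absolutely simple type, and let $S$ be a set of primes which are invertible in $R$. Suppose that $R$ satisfies $(\mathrm{CD}_\ell)$ for all $\ell\in S$.

If $\HH^1(K,G')$ is trivial for every field $K$ of the same characteristic with $\cd_\ell K\leq2$ for all $\ell\in S$, and every simply connected $K$-group $G'$ of the same type as $G$, then $\HH^1(R,G)$ is trivial. In particular, $\HH^1(R,G)$ is trivial in the following cases:
\begin{enumerate}[label=(\arabic*)]
\item $G$ has type $\mathrm{A}_n$, and $S$ consists of the primes dividing $2(n+1)$;
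\item $G$ has type $\mathrm{B}_n$, $\mathrm{C}_n$, non-trialitarian $\mathrm{D}_n$ or $\mathrm{G}_2$, and $S=\{2\}$;
\item $G$ has type $\mathrm{F}_4$, and $S=\{2,3\}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $E$ be a $G$-torsor, and choose $K\subseteq R^*$ as in Proposition~\ref{PR:cd}. By Theorem~\ref{TH:torsors}, $G_{R^*}$ descends to a $K$-group $G'$ of the same type, and then $E_{R^*}$ descends to a $G'$-torsor $E'$. Since $\cd_\ell K\leq2$ for $\ell\in S$, the torsor $E'$ is trivial. Thus $E(R^*)\neq\emptyset$. As $E$ is affine and finitely presented and $R^*$ is an elementary extension, $E(R)\neq\emptyset$.

In cases (1)--(3), the hypothesis about fields is known. It is due to Merkurjev and Suslin for inner type $\mathrm{A}$, and to Bayer-Fluckiger--Parimala \cite{BP1} and Berhuy--Frings--Tignol \cite{BFT} for the other classical types. For $\mathrm{G}_2$ and $\mathrm{F}_4$, it holds because octonion and Albert algebras with trivial degree-$3$ invariants are split. See \cite{Gil} for an account.
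\end{proof}

\begin{thm}\label{TH:Hasse}
Let $R$ be a connected $\Q$-algebra satisfying {\rm (PC)}, and suppose that $R[x]/(x^2+1)$ satisfies $(\mathrm{CD}_\ell)$ for all primes $\ell$. Let $G$ be a simply connected $R$-group of one of the types in {\rm (1)--(3)}. If a $G$-torsor $E$ becomes trivial under every homomorphism from $R$ to a real closed field, then $E$ is trivial.
\end{thm}

\begin{proof}
Choose $K\subseteq R^*$, $G'$ and $E'$ as in the previous proof. By Proposition~\ref{PR:cd}, $K$ has virtual cohomological dimension at most $2$. By the main theorem of \cite{BP2}, it is enough to show that $E'$ is trivial over the real closure of each ordering of $K$.

Fix an ordering. If $a_1,\dots,a_n\in K$ are positive, then the affine quadric $\sum_ia_ix_i^2=-1$ is locally homogeneous under the special orthogonal group and has no $K$-point. Hence it has no $R^*$-point. By \cite[Theorem~4.3.7]{BCR}, there is a homomorphism from $R^*$ to a real closed field $P$ which induces the given ordering on $K$. By assumption $E'(P)\neq\emptyset$, so $E'$ has a point over the real closure of $K$ by Tarski's principle.
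\end{proof}

\subsection{Structure Theorems for Algebras}

\begin{thm}\label{TH:structure}
Let $R$ be a connected ring which contains a field of characteristic not $2$ and satisfies {\rm (PC)}.
\begin{enumerate}[label=(\roman*)]
\item If the adjoint algebra with involution of a unimodular quadratic space $q$ over $R$ is a tensor product of $n$ quaternion algebras with involutions of the first kind, then $q$ is similar to an $n$-fold Pfister form.
\item Every Azumaya $R$-algebra of degree $8$ and exponent dividing $2$ has a subalgebra isomorphic to $R[x,y,z]/(x^2-a,y^2-b,z^2-c)$ with $a,b,c\in R^\times$.
\item If $3\in R^\times$, then every Albert algebra over $R$ is a first or second Tits construction.
\end{enumerate}
These statements also hold over every connected semilocal ring whose positive residue characteristics are large enough, the bound in {\rm (i)} depending on $n$.
\end{thm}

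\begin{proof}
Over fields, (i) is due to Becher \cite{Bec}, (ii) to Albert and Rowen \cite{Row}, and (iii) to Albert and Tits \cite[\S39]{KMRT}. Let $K$ be a coefficient field of a rich elementary extension $R^*$. By Theorem~\ref{TH:torsors}(ii), the objects and isomorphisms in each hypothesis descend from $R^*$ to $K$. (Albert algebras over rings are \'etale forms of the split one \cite{GPR}.) The conclusion then holds over $K$, hence over $R^*$. It asserts that finitely many polynomial equations over $R$ have a solution, so it holds over $R$. The last assertion follows by the ultraproduct argument of Corollary~\ref{CR:large}.
\end{proof}

\begin{thm}\label{TH:Witt}
Let $(A,\sigma)$ be an Azumaya algebra with involution over a connected semilocal ring $R$.
\begin{enumerate}[label=(\roman*)]
\item There are a field $F$, a central simple $F$-algebra with involution $(A',\sigma')$ of the same degree and type, and injective homomorphisms $W_\veps(A,\sigma)\to W_\veps(A',\sigma')$. In particular, the Witt ring of $R$ is a subring of the Witt ring of a field.
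\item If $\sigma$ is orthogonal and isotropic, and $(A,\sigma)$ is a tensor product of quaternion algebras with involution, then $\sigma$ is hyperbolic.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\Lambda$ be a coefficient ring of $R(T)$, with fraction field $F$, and descend $(A,\sigma)\otimes_RR(T)$ to $(A_0,\sigma_0)$ over $\Lambda$. By Lemma~\ref{LM:Nagata-Witt} and Corollary~\ref{CR:hermitian}, $W_\veps(A,\sigma)$ embeds in $W_\veps(A_0,\sigma_0)$. The latter embeds in the Witt group over $F$, because a Lagrangian over $F$ meets a unimodular lattice in a Lagrangian. When $A=R$, all these maps are ring homomorphisms.

(ii) Descend the factors separately. The form $\langle1\rangle$ over $(A_0,\sigma_0)$ is isotropic by Corollary~\ref{CR:hermitian}. By \cite{Bec}, it becomes hyperbolic over the function field of the Severi--Brauer variety of $A_0\otimes_\Lambda F$. By Karpenko's hyperbolicity theorem \cite{Kar}, it is then hyperbolic over $F$. Hence $\langle1\rangle$ is trivial in $W_1(A,\sigma)$ by (i), and so it is hyperbolic \cite[Theorem~2.8]{Fir}.
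\end{proof}

\subsection{Exact Sequences of Witt Groups}
\label{subsec:exact}

Exactness is an existence statement. Nevertheless, it can be carried from fields to coefficient rings in every characteristic.

\begin{prp}\label{PR:exact}
Let $\Lambda\to R$ be a coefficient ring of a connected rich ring, and let $\calW$ be a complex of Witt groups over $\Lambda$. If $\calW(k)$ is exact for every field $k$ over $\Lambda$, then $\calW(R)$ is exact.
\end{prp}

\begin{proof}
By Corollary~\ref{CR:hermitian}, $\calW(R)\cong\calW(\Lambda)$, so we may assume that $\Lambda$ is not a field. Let $F$ be its fraction field, and let $\Lambda_i$ be its completions at the maximal ideals, with fraction fields $F_i$ and residue fields $k_i$. Then $\calW(\Lambda_i)\cong\calW(k_i)$ by \cite[II.\S4]{Knu}. It is therefore enough to show that
\[
0\to\calW(\Lambda)\to\calW(F)\oplus\bigoplus_i\calW(\Lambda_i)\to\bigoplus_i\calW(F_i)\to0
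\]
is exact. Consider one term $W_\veps(A,\sigma)$. Replacing $\Lambda$ with the factors of the $\sigma$-fixed subring of the center of $A$, we may assume that $(A,\sigma)$ is Azumaya over $\Lambda$. As $\Lambda_i$ is complete, every finite $A_{F_i}$-module is extended from a projective $A_{\Lambda_i}$-module.

Exactness on the left was noted in the proof of Theorem~\ref{TH:Witt}. In the middle, let $f$ be a space over $F$ which is Witt equivalent over each $F_i$ to a unimodular space $u_i$ defined over $\Lambda_i$. After adding hyperbolic spaces, $f_{F_i}\cong(u_i)_{F_i}$ for all $i$. The lattices $u_i$ then glue to a unimodular lattice in $f$.

On the right, let $f_i$ be a space over $F_i$ for each $i$. A lattice in its underlying module carries some unimodular $\veps$-hermitian form $u_i$, because such forms exist on the geometric closed fiber and $k_i$ is infinite. The space $f_i\oplus(2\deg A-1)\cdot u_i$ is free of even rank over $A_{F_i}$. After adding hyperbolic planes, these ranks agree. By weak approximation for Gram matrices, the resulting spaces all come from one space over $F$.
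\end{proof}

We illustrate this with the octagon, whose maps $\pi_1,\pi_2,\rho_1,\rho_2$ are defined in \cite[\S3.1]{Fir}. It is attached to an Azumaya algebra with involution $(A,\sigma)$ and anticommuting skew-symmetric units $\lambda,\mu$ with $\lambda^2\in R$. We write $B$ for the centralizer of $\lambda$.

\begin{cor}[{First \cite[Theorem~3.4]{Fir}}]
The octagon is exact over every semilocal ring $R$ in which $2$ is invertible.
\end{cor}

\begin{proof}
The octagon is a complex of Witt groups \cite[Proposition~3.5]{Fir}, and its maps commute with Scharlau transfers. Over fields, it is exact by \cite{GM}; see also \cite[\S3.2]{Fir}. We may assume that $R$ is connected. The parameter $\veps$ of \cite{Fir} can then be scaled to $\pm1$, by Hilbert's Theorem~90. By Lemma~\ref{LM:Nagata-Witt}, we may also assume that $R$ is rich. Let $\Lambda$ be a coefficient ring. In view of Proposition~\ref{PR:exact}, it remains to descend the data to $\Lambda$.

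The pair $(A,\sigma)$ descends to some $(A_0,\sigma_0)$. Scaling $\lambda$ by a unit of $R$ does not change any kernel or image in the octagon, so we may assume that $\lambda^2=a\in\Lambda^\times$. The scheme $\{x\in A_0: x^{\sigma_0}=-x,\ x^2=a\}$ is locally homogeneous under $\uU^0(A_0,\sigma_0)$. Indeed, after adjoining $\sqrt a$, it parametrizes pairs of complementary Lagrangians of $\langle1\rangle$. Thus, after conjugating by a unitary element, $\lambda$ descends.

The skew-symmetric elements of $A_0$ which anticommute with $\lambda$ form a $\Lambda$-summand $M$. Since $M_R$ contains the unit $\mu$, condition \ref{C1} implies that $M$ contains a unit $\mu_0$. Then $\mu=\mu_0b$ with $b\in B^\times$. Replacing $\mu_0$ with $\mu$ changes $\pi_2$ into $b^{-1}\pi_2$ and $\rho_2$ into $g\mapsto\rho_2(bg)$, and leaves $\pi_1$ and $\rho_1$ as they are. The octagons attached to $\mu_0$ and $\mu$ are therefore isomorphic.
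\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem{BP1} E.~Bayer-Fluckiger and R.~Parimala, \emph{Galois cohomology of the classical groups over fields of cohomological dimension $\leq2$}, Invent. Math. 122 (1995).

\bibitem{BP2} E.~Bayer-Fluckiger and R.~Parimala, \emph{Classical groups and the Hasse principle}, Ann. of Math. 147 (1998).

\bibitem{Bec} K.~J. Becher, \emph{A proof of the Pfister factor conjecture}, Invent. Math. 173 (2008).

\bibitem{BFT} G.~Berhuy, C.~Frings and J.-P. Tignol, \emph{Galois cohomology of the classical groups over imperfect fields}, J. Pure Appl. Algebra 211 (2007).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Ces} K.~\v{C}esnavi\v{c}ius, \emph{Grothendieck--Serre in the quasi-split unramified case}, Forum Math. Pi 10 (2022).

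\bibitem{CF} K.~\v{C}esnavi\v{c}ius and R.~Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

\bibitem{CGR} V.~Chernousov, P.~Gille and Z.~Reichstein, \emph{Reduction of structure for torsors over semilocal rings}, Manuscripta Math. 126 (2008).

\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive Groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem{EG} D.~Estes and R.~Guralnick, \emph{Module equivalences: local to global when primitive polynomials represent units}, J. Algebra 77 (1982).

\bibitem{Fir} U.~A. First, \emph{An $8$-periodic exact sequence of Witt groups of Azumaya algebras with involution}, arXiv:1910.03232.

\bibitem{Gab} O.~Gabber, \emph{Some theorems on Azumaya algebras}, in: Groupe de Brauer, Lecture Notes in Math. 844, Springer, 1981.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev and J.-P. Serre, \emph{Cohomological Invariants in Galois Cohomology}, Amer. Math. Soc., 2003.

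\bibitem{GPR} S.~Garibaldi, H.~P. Petersson and M.~L. Racine, \emph{Albert Algebras over Commutative Rings}, Cambridge Univ. Press, 2024.

\bibitem{Gil} P.~Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\leq2$}, Lecture Notes in Math. 2238, Springer, 2019.

\bibitem{GN} P.~Gille and E.~Neher, \emph{Springer's odd degree extension theorem for quadratic forms over semilocal rings}, Indag. Math. 32 (2021).

\bibitem{GS} P.~Gille and A.~Stavrova, \emph{$R$-equivalence on group schemes}, arXiv:2107.01950.

\bibitem{GM} N.~Grenier-Boley and M.~G. Mahmoudi, \emph{Exact sequences of Witt groups}, Comm. Algebra 33 (2005).

\bibitem{Guo} N.~Guo, \emph{The Grothendieck--Serre conjecture over semilocal Dedekind rings}, Transform. Groups 27 (2022).

\bibitem{Kar} N.~A. Karpenko, \emph{Hyperbolicity of orthogonal involutions}, with an appendix by J.-P. Tignol, Doc. Math., Extra Volume Suslin (2010).

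\bibitem{Knu} M.-A. Knus, \emph{Quadratic and Hermitian Forms over Rings}, Springer, 1991.

\bibitem{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost and J.-P. Tignol, \emph{The Book of Involutions}, Amer. Math. Soc., 1998.

\bibitem{Liu} F.~Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem{Mer} A.~S. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem{MS} A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem{OPZ} M.~Ojanguren, I.~Panin and K.~Zainoulline, \emph{On the norm principle for quadratic forms}, J. Ramanujan Math. Soc. 19 (2004).

\bibitem{Row} L.~H. Rowen, \emph{Central simple algebras}, Israel J. Math. 29 (1978).

\bibitem{Tur} A.~Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.

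\bibitem{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\end{thebibliography}

\end{document}
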